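\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\cut}{cut}

\begin{document}

\title{Motif Correlation Clustering and Multicut\\ Below the Logarithmic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Correlation clustering with arbitrary weights is equivalent to minimum multicut, for which the best known approximation ratio has been logarithmic since the region growing algorithm of Garg, Vazirani and Yannakakis from 1993. We go below this bound, for graphs and for motifs of any fixed size. For every $\varepsilon>0$ we obtain ratio $\varepsilon\log n$ in quasi-polynomial time, and for every $\delta>0$ we obtain ratio $O(\sqrt{\log n})$ in time $\exp(n^{\delta})$. In the ratio and in the superpolynomial part of the running time, $n$ can be replaced by the number $m$ of dissimilar motifs or terminal pairs. In particular, ratio $\varepsilon\log m$ is achieved in polynomial time when $m\le\exp((\log n)^{c})$, where $c=c(\varepsilon)>0$. The algorithm rounds a semidefinite hierarchy. The analysis finds a region with a cheap boundary on which a logarithmic Sobolev inequality holds. On that region, conditioning on a few terminals makes the relaxation nearly integral.
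\end{abstract}

\section{Introduction}

In correlation clustering, proposed by Bansal, Blum and Chawla~\cite{BBC}, pairs of objects carry evidence of being similar or dissimilar. The task is to group the objects, into any number of clusters, so that as little evidence as possible is contradicted. Li, Puleo and Milenkovic~\cite{LPM} extended the model from pairs to \emph{motifs}, that is, to sets of up to $k$ objects. A motif has one cost for being split and another for being kept inside a cluster.

How well these problems can be approximated depends on the weights. Suppose that the two costs of every $k$-set add up to one. Then a $2k$-approximation is known~\cite{LPM}; see also~\cite{GVW}. For unweighted complete graphs the ratio has reached $1.3865+\varepsilon$~\cite{GSS}. These models require evidence on every tuple, and they leave no room for missing observations.

With arbitrary weights, the problem on graphs is equivalent to minimum multicut~\cite{CGW,DEFI}. Region growing approximates multicut with $m$ terminal pairs within $O(\log m)$~\cite{GVY}. This gives $O(\log n)$ for correlation clustering on $n$ vertices, which is still the best known ratio (see, e.g.,~\cite{Adr}). Fukunaga~\cite{Fuk} obtained $O(k\log n)$ for motifs. The semidefinite approach that brought sparsest cut down to $O(\sqrt{\log n})$~\cite{ARV} does not carry over: Agarwal, Charikar, Makarychev and Makarychev showed that the corresponding relaxation of multicut has integrality gap $\Omega(\log n)$~\cite{ACMM}. Constant ratios are NP-hard under the Unique Games Conjecture~\cite{CKKRS}, of which a proof has recently been announced~\cite{UGT}.

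We are not aware of any asymptotic improvement on $O(\log n)$ even in time $\exp(n^{\delta})$. The subexponential multicut algorithm of Arora, Barak and Steurer~\cite{ABS} controls the fraction of edges that are cut, and it does not give a sublogarithmic ratio on all instances. Enumerating the partitions of the terminals gives a constant ratio, but takes time $m^{O(m)}\mathrm{poly}(n)$; see~\cite{FKLM}.

Our main contribution is a trade-off between ratio and running time that breaks the logarithmic barrier. It holds for arbitrary nonnegative weights and for any mixture of motifs of bounded size. Let $m$ be the number of motifs that have a positive cost for being kept together. For $1\le h\le\log m$ we obtain
\[
\text{ratio}\quad O\Big(\frac{\log m}{\sqrt h}\Big)
\qquad\text{in time}\qquad
\exp\Big(\log^2 m\cdot O\Big(\frac{\log m}{h}\Big)^{h}\Big)\cdot\mathrm{poly}(n).
\]
Constant $h$ gives ratio $\varepsilon\log m$ in quasi-polynomial time. Taking $h$ proportional to $\log m$ gives ratio $O(\sqrt{\log m})$ in subexponential time. Both statements are new already for multicut. They also limit possible hardness results: logarithmic hardness of the kind known for set cover would put NP in quasi-polynomial time. We do not obtain a sublogarithmic ratio in polynomial time for all $m$, and that question remains open.

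The closest earlier method is that of~\cite{ABS}, which decomposes a graph into pieces with few large eigenvalues and solves each piece by enumeration. That decomposition cannot be improved to leave polylogarithmically many such eigenvalues~\cite{MS}. We reach a polylogarithmic count by using a different Markov chain, built from the lengths in a semidefinite solution, and by charging the boundary to the value of that solution. Several ingredients are known. Rounding by conditioning is due to Barak, Raghavendra and Steurer~\cite{BRS} and Guruswami and Sinop~\cite{GS}, and we use the entropy version of Raghavendra and Tan~\cite{RT}. Extremal functions of entropy minus energy were studied by Rothaus~\cite{Rot}. Our estimate of how far a random walk travels is a version of the Varopoulos--Carne bound~\cite{Var,Car}. We prove the forms of these three ingredients that we need. We use Gross's hypercontractivity theorem~\cite{Gro,DSC} and the labeling algorithm of Kleinberg and Tardos~\cite{KT} as black boxes.

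\section{Notation and problem formulation}

Let $V$ be a set of $n$ vertices, and let $\mathcal K$ be a family of subsets of $V$, called motifs, of sizes between $2$ and $k$. Each $K\in\mathcal K$ has rational weights $w_K^+,w_K^-\ge0$. The \emph{mixed motif correlation clustering} problem is to find a partition $C=(C_1,\dots,C_s)$ of $V$ that attains
\begin{equation*}
\text{(MMCC)}\qquad
\min_{C}\ \sum_{K\text{ inside a cluster}}w_K^-\ +\sum_{K\text{ split}}w_K^+ .
\end{equation*}
We assume no relation among the weights, so the relevance factors of~\cite{LPM} can be absorbed into them. A motif is \emph{dissimilar} if $w_K^->0$. We write $m\ge1$ for an upper bound on the number of dissimilar motifs; one can always take $m=n^k$.

It is convenient to work with hard constraints. An instance of \emph{motif multicut} consists of a graph $G=(V,E)$ with capacities $c_{uv}>0$ and a family $\mathcal F$ of \emph{forbidden} vertex sets, of sizes between $2$ and $k$. A set is \emph{admissible} if it contains no forbidden set. The task is to partition $V$ into admissible sets so that the total capacity of the edges between different parts is minimum. We denote this minimum by $\OPT$. For $k=2$ this is minimum multicut.

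The vertices that lie in forbidden sets are the \emph{terminals}. They form a set $R$, and $p\ge2$ denotes an upper bound on $|R|$. We write $[p]=\{1,\dots,p\}$, and $\cut(S)$ for the capacity of the edges with exactly one endpoint in $S$. A sum over $uv\in E$ counts each edge once. In running times, $\mathrm{poly}$ stands for a fixed polynomial in the input length.

The following routine reduction is proved in Appendix~\ref{app:red}.

\begin{proposition}\label{prop:red}
A $\rho$-approximation for motif multicut with $p=km$ yields a $(k-1)\rho$-approximation for MMCC, with polynomial overhead.
\end{proposition}

The components of $G$ can be treated separately, and an admissible component needs no cutting. We therefore assume that $G$ is connected and that $\mathcal F\neq\emptyset$.

\section{Main results}

Fix a real parameter $h$, and put
\begin{equation}\label{eq:param}
L=\ln(2p),\qquad 1\le h\le L,\qquad
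D=\Big(e\Big(1+\frac{2L}{h}\Big)\Big)^{h},\qquad
r=\lceil 8k^2DL\rceil .
\end{equation}

A part without terminals can be merged with any other part at no cost. Hence some optimal solution is described by a labeling $\sigma:V\to[p]$. We relax the labeling to a family of local distributions. Call $B\subseteq V$ \emph{small} if $|B|\le r+k$ and $|B\setminus R|\le3$. For every small $B$ the relaxation has a probability distribution $\PP_B$ on $[p]^B$. By the first constraint below, we may write $\PP$ and $\E$ without a subscript for anything that depends only on the labels of a small set.
\begin{align}
\textbf{SDP}\qquad \min\ &\sum_{uv\in E}c_{uv}\,d_{uv},\qquad\text{where } d_{uv}=\PP[\sigma_u\ne\sigma_v],\notag\\
\text{s.t.}\ \ &\PP_{B'}\text{ is the marginal of }\PP_B\quad\text{(for all small $B'\subseteq B$)},\label{eq:cons}\\
&\PP[\sigma\text{ is constant on }F]=0\quad\text{(for all $F\in\mathcal F$)},\label{eq:forb}\\
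&\Big(\E\big[\mathbf 1\{\sigma_T=a\}\,\chi_y^i\,\chi_z^i\big]\Big)_{y,z\in R\cup\{0\}}\succeq0 .\label{eq:psd}
\end{align}
Here $\chi^i_0=1$ and $\chi^i_z=\mathbf 1\{\sigma_z=i\}$. Constraint~\eqref{eq:psd} is imposed for all $T\subseteq R$ with $|T|\le r$, all $a\in[p]^T$ and all $i\in[p]$. The program has size $p^{O(r)}\mathrm{poly}$, and its constraints are implied by $O(r)$ levels of the Lasserre hierarchy. Its value $Z$ is at most $\OPT$. All triples are small, so $d$ satisfies the triangle inequality.

For $T$ and $a$ as above with $\PP[\sigma_T=a]>0$, define
\[
x^a_{ui}=\PP[\sigma_u=i\mid\sigma_T=a],\qquad
A(a,i)=\Big\{z\in R:\ x^a_{zi}>1-\frac1k\Big\}.
\]
Each $A(a,i)$ is admissible. Indeed, if it contained a forbidden set, then by the union bound all vertices of that set would have label $i$ with positive probability, contrary to~\eqref{eq:forb}.

The rounding procedure uses these sets as the labels of a \emph{uniform metric labeling} instance. In that problem every vertex receives a label at a given nonnegative assignment cost, and an edge costs its capacity if its endpoints receive different labels. Kleinberg and Tardos~\cite{KT} gave a deterministic polynomial-time $2$-approximation for it. We give cost $0$ to the assignments that we allow and a prohibitively large cost to all others.

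\begin{algorithm}[h]
\caption{Rounding procedure with parameter $h$.}\label{alg}
\begin{algorithmic}
\STATE Solve \textbf{SDP}
\STATE Let $\mathcal A$ be the family of all sets $A(a,i)$
\STATE Allow a terminal $z$ to take a label $A\in\mathcal A$ only if $z\in A$
\STATE Allow every other vertex to take any label in $\mathcal A$
\STATE Run the Kleinberg--Tardos algorithm on $G$ with these labels
\STATE Output the nonempty label classes
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
For every $1\le h\le\ln(2p)$, Algorithm~\ref{alg} runs in time $\exp(O(k^2DL^2))\cdot\mathrm{poly}$ and outputs a partition into admissible sets of cost at most
\[
\frac{1280\,k\ln(2p)}{\sqrt h}\cdot Z\ \le\ \frac{1280\,k\ln(2p)}{\sqrt h}\cdot\OPT .
\]
\end{theorem}
\begin{proof} See Appendix~\ref{app:main}. \end{proof}

We have made no attempt to reduce the constant.

\begin{corollary}\label{cor:main}
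Fix $k$. For MMCC with arbitrary weights, and for multicut with at most $m$ terminal pairs, the following guarantees hold for all sufficiently large $m$.
\begin{enumerate}
\item[(a)] For every fixed $0<\varepsilon<1$, ratio $\varepsilon\ln m$ in time $\exp\big((\ln m)^{O(1/\varepsilon^2)}\big)\cdot\mathrm{poly}$.
\item[(b)] For every fixed $0<\gamma<\frac12$, ratio $O\big((\ln m)^{1-\gamma}\big)$ in time $\exp(m^{o(1)})\cdot\mathrm{poly}$.
\item[(c)] For every fixed $\delta>0$, ratio $O(\sqrt{\ln m})$ in time $\exp(m^{\delta})\cdot\mathrm{poly}$.
\end{enumerate}
The same statements hold with $n$ in place of $m$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:red} and Theorem~\ref{thm:main} with $p=km$. For (a), take $h=\Theta(k^4/\varepsilon^2)$. For (b), take $h=L^{2\gamma}$, so that $\ln D=O(L^{2\gamma}\ln L)=o(\ln m)$. For (c), take $h=\delta'L$. Then $\ln D=L\,\delta'\ln(e(1+2/\delta'))$, and the coefficient of $L$ tends to $0$ with $\delta'$. For the last sentence, take $m=n^k$ and rescale $\varepsilon$ and $\delta$.
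\end{proof}

The time in (a) is polynomial when $m\le\exp((\ln n)^{c})$, for a suitable $c=c(k,\varepsilon)>0$. Likewise, (c) gives ratio $O(\sqrt{\ln m})$ in polynomial time when $m$ is at most a fixed power of $\ln n$.

\begin{corollary}
Consider multicut, or MMCC with $k$ fixed. Unless NP has quasi-polynomial-time algorithms, there is no $c>0$ for which approximation within $c\ln n$ is NP-hard. Under the Exponential Time Hypothesis, approximation within a factor $\omega(\sqrt{\ln n})$ is not NP-hard.
\end{corollary}
\begin{proof}
The first claim follows from Corollary~\ref{cor:main}(a). For the second, suppose that a reduction maps 3SAT instances of size $s$ to instances with at most $s^b$ vertices. Corollary~\ref{cor:main}(c) with $\delta<1/b$ then solves 3SAT in time $2^{o(s)}$.
\end{proof}

We now describe the idea behind Theorem~\ref{thm:main}. Conditioning makes the labels of two \emph{independently} chosen terminals nearly independent. Terminals that are close in the metric $d$, on the other hand, usually have equal labels. If some random walk connects nearby terminals and has few slowly decaying eigenfunctions, these two facts force the labels to be nearly deterministic. The whole graph need not carry such a walk. The next theorem finds a region, described by a weight function $f^2$, that carries one and has a cheap boundary.

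\begin{theorem}\label{thm:local}
Let $G=(V,E)$ be connected, with capacities $c_{uv}>0$ and lengths $\ell_{uv}>0$ such that $\sum_{uv\in E}c_{uv}\ell_{uv}=\frac12$. Let $d$ be a pseudometric on $V$ with $d_{uv}\le\ell_{uv}$ for $uv\in E$. Let $L,h\ge1$ and $t>0$, and put $D=(e(1+2L/h))^h$. Let $\pi$ be a probability distribution on $V$, with support $\Omega$, whose nonzero values are at least $e^{-L}$.

Then there are a function $f:V\to(0,\infty)$, for which $\nu_u=\pi_uf_u^2$ is a probability distribution, and a pair $(X,Y)$ of random vertices, each with law $\nu$, that have the following properties.
\begin{enumerate}
\item[(i)] $\displaystyle\sum_{uv\in E}c_{uv}|f_u^2-f_v^2|\le\sqrt{\frac{L}{ht}}$\quad and\quad $\displaystyle\sum_{uv\in E}c_{uv}\ell_{uv}(f_u^2+f_v^2)\le2$.
\item[(ii)] $\E\,d_{XY}\le2\sqrt{tL}$.
\item[(iii)] Every positive semidefinite matrix $\Gamma\in\RR^{\Omega\times\Omega}$ satisfies
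\[
\sum_{z\in\Omega}\nu_z\Gamma_{zz}\ \le\
\Big(D\sum_{y,z\in\Omega}\nu_y\nu_z\Gamma_{yz}^2\Big)^{1/2}
+\E\big[\Gamma_{XX}+\Gamma_{YY}-2\Gamma_{XY}\big].
\]
\end{enumerate}
\end{theorem}
\begin{proof} See Appendix~\ref{app:local}. \end{proof}

To make $X$ and $Y$ close we take $t$ of order $1/L$. The boundary cost in (i) is then of order $L/\sqrt h$, whereas region growing pays order $L$.

\appendix

\section{Proof of Proposition~\ref{prop:red}}\label{app:red}

Choose a vertex $v_K$ in each motif $K$. If $w_K^+>0$, join $v_K$ to every other vertex of $K$ by an edge of capacity $w_K^+$. If $w_K^->0$, create a new vertex $v_K'$, join it to $v_K$ by an edge of capacity $w_K^-$, and forbid the set $(K\setminus\{v_K\})\cup\{v'_K\}$. Parallel edges are merged by adding their capacities. There are at most $km$ terminals.

Given a clustering of $V$, put $v_K'$ in the cluster of $v_K$ if $K$ is split, and in a singleton otherwise. All parts are admissible, and the capacity that is cut is at most $k-1$ times the MMCC cost.

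Conversely, restrict a partition into admissible sets to $V$. If $K$ is split and $w_K^+>0$, then one of its edges of capacity $w_K^+$ is cut. If $K$ is not split and $w_K^->0$, then $v'_K$ lies outside the part containing $K$, so the edge $v_Kv'_K$ is cut. Hence the MMCC cost is at most the capacity that is cut. \qed

\section{Proof of Theorem~\ref{thm:local}}\label{app:local}

Put $\tau=2ht$ and $\mu_u=\sum_{v:\,uv\in E}c_{uv}\ell_{uv}$. Then $\mu$ is a strictly positive probability distribution on $V$. Note also that $|\Omega|\le e^L$. For a probability distribution $\rho$ and real functions $g,g'$ on $V$, write
\begin{gather*}
\langle g,g'\rangle_\rho=\sum_u\rho_ug_ug'_u,\qquad
\|g\|_\rho^2=\langle g,g\rangle_\rho,\\
\Ent_\rho(g^2)=\sum_u\rho_ug_u^2\ln g_u^2-\|g\|^2_\rho\ln\|g\|_\rho^2,\\
\En(g,g')=\sum_{uv\in E}\frac{c_{uv}}{\ell_{uv}}(g_u-g_v)(g'_u-g'_v),\qquad \En(g)=\En(g,g),
\end{gather*}
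with the convention $0\ln0=0$.

\medskip\noindent\textbf{Step 1:} \emph{The function $f$, and property (i).}
Among all $g:V\to\RR$ with $\|g\|_\pi=1$, let $f$ maximize
\begin{equation}\label{eq:W}
\Ent_\pi(g^2)-\tau\,\En(g)-L\|g\|_\mu^2 ,
\end{equation}
and let $W$ be the maximum. Every such $g$ has $g^2\le e^L$ on $\Omega$, so $\Ent_\pi(g^2)\le L$. Thus the continuous function~\eqref{eq:W} tends to $-\infty$ as $\|g\|_\mu\to\infty$, and the maximum is attained. Replacing $f$ by $|f|$, we may assume that $f\ge0$.

The constant function $1$ shows that $W\ge-L$. Therefore
\begin{equation}\label{eq:budget}
\tau\,\En(f)+L\|f\|_\mu^2\le2L .
\end{equation}
In particular, $\sum_{uv\in E}c_{uv}\ell_{uv}(f_u^2+f_v^2)=\|f\|_\mu^2\le2$. By the AM--GM inequality,~\eqref{eq:budget} also gives $\En(f)\|f\|_\mu^2\le L/\tau$. The Cauchy--Schwarz inequality now yields
\begin{align*}
\sum_{uv\in E}c_{uv}|f_u^2-f_v^2|
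&\le\En(f)^{1/2}\Big(\sum_{uv\in E}c_{uv}\ell_{uv}(f_u+f_v)^2\Big)^{1/2}\\
&\le\big(2\,\En(f)\|f\|_\mu^2\big)^{1/2}\le\sqrt{\frac{L}{ht}} .
\end{align*}
This proves (i).

\medskip\noindent\textbf{Step 2:} \emph{A logarithmic Sobolev inequality for $\nu$.}
Define the bilinear form
\[
H(g,g')=\tau\,\En(g,g')+L\langle g,g'\rangle_\mu+W\langle g,g'\rangle_\pi .
\]
By maximality and homogeneity,
\begin{equation}\label{eq:max}
\Ent_\pi(g^2)\le H(g,g)\quad\text{for all }g:V\to\RR,\qquad\text{with equality for }g=f .
\end{equation}
(If $g$ vanishes on $\Omega$, the left side is zero and the right side is nonnegative.)

We first show that $f>0$. Otherwise, since $G$ is connected, some vertex $u$ with $f_u=0$ has a neighbor at which $f$ is positive. Raise $f_u$ to a small $\epsilon>0$. The right side of~\eqref{eq:max} decreases by a quantity of order $\epsilon$, while the left side changes by $O(\epsilon^2\ln(1/\epsilon))$. This contradicts~\eqref{eq:max}.

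Next, for any $\varphi:V\to\RR$, substitute $f(1+\epsilon\varphi)$ for $g$ in~\eqref{eq:max}. The two sides must have the same derivative at $\epsilon=0$, which means that
\begin{equation}\label{eq:EL}
\sum_u\nu_u\varphi_u\ln f_u^2=H(f,f\varphi).
\end{equation}
Define conductances $\kappa_{uv}=c_{uv}f_uf_v/\ell_{uv}$ for $uv\in E$, and $\kappa_{uv}=0$ otherwise. Put $\En_f(g)=\sum_{uv\in E}\kappa_{uv}(g_u-g_v)^2$. The identity
\[
(f_ug_u-f_vg_v)^2=f_uf_v(g_u-g_v)^2+(f_u-f_v)(f_ug_u^2-f_vg_v^2)
\]
shows that $H(fg,fg)=\tau\,\En_f(g)+H(f,fg^2)$. Directly from the definition of entropy,
\[
\Ent_\pi(f^2g^2)=\Ent_\nu(g^2)+\sum_u\nu_ug_u^2\ln f_u^2 .
\]
Apply~\eqref{eq:max} to $fg$ and subtract~\eqref{eq:EL} with $\varphi=g^2$. We obtain
\begin{equation}\label{eq:LSI}
\Ent_\nu(g^2)\le\tau\,\En_f(g)\qquad\text{for all }g:V\to\RR .
\end{equation}

\medskip\noindent\textbf{Step 3:} \emph{There are at most $D$ small eigenvalues.}
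Let $\Delta$ be the Laplacian $(\Delta g)_u=\sum_v\kappa_{uv}(g_u-g_v)$. Every $g:\Omega\to\RR$ has a unique extension $\hat g$ to $V$ with $\Delta\hat g=0$ outside $\Omega$. The map $\Delta':g\mapsto(\Delta\hat g)|_\Omega$ is a Schur complement of $\Delta$. It is therefore the Laplacian of a connected graph on $\Omega$ with nonnegative weights, and $g^{\top}\Delta'g=\En_f(\hat g)$.

Thus $Q=-\mathrm{diag}(\nu)^{-1}\Delta'$ generates a continuous-time Markov chain on $\Omega$ that is reversible with respect to $\nu$. Applying~\eqref{eq:LSI} to $\hat g$ gives
\[
\Ent_\nu(g^2)\le-\tau\langle g,Qg\rangle_\nu\qquad\text{for all }g:\Omega\to\RR .
\]
The hypercontractivity theorem (\cite{Gro}; see \cite[Theorem~3.5]{DSC}) states that a finite reversible chain satisfying this inequality also satisfies
\begin{equation}\label{eq:hyper}
\|e^{sQ}g\|_{L^q(\nu)}\le\|g\|_{\nu}\qquad\text{whenever } 2\le q\le1+e^{4s/\tau}.
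\end{equation}

Let $(\psi_j)$ be an orthonormal basis of $L^2(\Omega,\nu)$ with $-Q\psi_j=\lambda_j\psi_j$, where $\lambda_j\ge0$. Let $J=\{j:\lambda_j\le1/t\}$. Put $q=2+2L/h$ and $s=\frac\tau4\ln(q-1)$. Every $g$ in the span of $(\psi_j)_{j\in J}$ can be written as $e^{sQ}g'$ with $\|g'\|_\nu\le e^{s/t}\|g\|_\nu$. Since $e^{s/t}=(q-1)^{h/2}$, inequality~\eqref{eq:hyper} gives
\[
\|g\|_{L^q(\nu)}\le(q-1)^{h/2}\|g\|_\nu .
\]
Fix $z\in\Omega$, let $\Phi_z=\sum_{j\in J}\psi_j(z)^2$, and take $g=\sum_{j\in J}\psi_j(z)\psi_j$. Then $g_z=\|g\|_\nu^2=\Phi_z$, so
\[
\nu_z^{1/q}\,\Phi_z\le(q-1)^{h/2}\,\Phi_z^{1/2},
\qquad\text{that is,}\qquad
\Phi_z\le(q-1)^h\nu_z^{-2/q}.
\]
Averaging over $z$ and using H\"older's inequality, we get
\begin{equation}\label{eq:rank}
|J|=\sum_{z\in\Omega}\nu_z\Phi_z\le(q-1)^h\sum_{z\in\Omega}\nu_z^{1-2/q}
\le(q-1)^h|\Omega|^{2/q}\le(q-1)^he^h=D .
\end{equation}

\medskip\noindent\textbf{Step 4:} \emph{The pair $(X,Y)$, and property (ii).}
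Let $\kappa_u=\sum_v\kappa_{uv}$. Start a walk on $V$ at a vertex $X$ drawn from $\nu$. At a vertex $u$, the walk
\[
\text{stops with probability }\frac{\nu_u}{\nu_u+t\kappa_u},\qquad
\text{moves to $v$ with probability }\frac{t\kappa_{uv}}{\nu_u+t\kappa_u}.
\]
Since $G$ is connected and $f>0$, the walk stops after finitely many moves in expectation, from every starting vertex. Let $Y$ be the vertex at which it stops.

The expected numbers of visits $N_u$ are the unique solution of the system
\[
N_u=\nu_u+\sum_vN_v\,\frac{t\kappa_{uv}}{\nu_v+t\kappa_v},
\]
so $N_u=\nu_u+t\kappa_u$. Hence $Y$ has law $\nu$, and the expected number of moves from $u$ to $v$ is $t\kappa_{uv}$. Let $U$ be the sum of $d_{uv}^2$ over all moves $u\to v$ of the walk. By (i),
\begin{equation}\label{eq:QV}
\E\,U=2t\sum_{uv\in E}\kappa_{uv}d_{uv}^2\le t\sum_{uv\in E}c_{uv}\ell_{uv}\cdot2f_uf_v\le2t .
\end{equation}

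Fix $\xi>0$ and $z\in\Omega$, and put $b_{uv}=\tanh(\xi(d_{zv}-d_{zu}))$. Note that $b_{uv}=-b_{vu}$. Let $M$ be the product of $1+b_{uv}$ over all moves $u\to v$ of the walk. We claim that $\E M\le1$.

For an integer $j\ge1$, let $g_u\ge0$ be the expectation of $M\cdot\mathbf 1\{\text{at most $j$ moves}\}$ for the walk started at $u$. This quantity is finite and nondecreasing in $j$. Conditioning on the first step therefore gives
\[
(\nu_u+t\kappa_u)\,g_u\le\nu_u+t\sum_v\kappa_{uv}(1+b_{uv})\,g_v .
\]
Multiply by $g_u$ and sum over $u$. The terms containing $b$ cancel by antisymmetry, and what remains is
\[
\|g\|_\nu^2+t\,\En_f(g)\le\langle g,1\rangle_\nu .
\]
Since $\langle g,1\rangle_\nu^2\le\|g\|_\nu^2$, it follows that $\langle g,1\rangle_\nu\le1$. Letting $j\to\infty$ proves the claim.

For every real $x$ we have $1+\tanh x=e^x/\cosh x\ge e^{x-x^2/2}$. Moreover, $|d_{zv}-d_{zu}|\le d_{uv}$. On the event $X=z$, the increments $d_{zv}-d_{zu}$ along the walk add up to $d_{XY}$. On this event, therefore, $M\ge\exp(\xi d_{XY}-\xi^2U/2)$. Summing the claim over $z\in\Omega$, we find that
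\[
\E\exp\big(\xi\,d_{XY}-\xi^2U/2\big)\le|\Omega|\le e^L .
\]
By Jensen's inequality and~\eqref{eq:QV}, $\E\,d_{XY}\le L/\xi+\xi t$. The choice $\xi=\sqrt{L/t}$ proves (ii).

\medskip\noindent\textbf{Step 5:} \emph{Property (iii).}
The extensions of the eigenfunctions satisfy $(\Delta\hat\psi_j)_u=\lambda_j\nu_u\hat\psi_j(u)$ at every $u\in V$. Let $g_u$ now denote the expectation of $\psi_j(Y)$ for the walk started at $u$. Conditioning on the first step gives
\[
\nu_ug_u+t(\Delta g)_u=\nu_u\hat\psi_j(u)\qquad(u\in V).
\]
The matrix $\mathrm{diag}(\nu)+t\Delta$ is positive definite, so this system has a unique solution, namely $g=\hat\psi_j/(1+t\lambda_j)$. Consequently $\E[\psi_i(X)\psi_j(Y)]$ equals $1/(1+t\lambda_j)$ if $i=j$, and $0$ otherwise.

Expand $\Gamma_{yz}=\sum_{i,j}\gamma_{ij}\psi_i(y)\psi_j(z)$. Then
\begin{gather*}
\sum_z\nu_z\Gamma_{zz}=\sum_j\gamma_{jj},\qquad
\sum_{y,z}\nu_y\nu_z\Gamma_{yz}^2=\sum_{i,j}\gamma_{ij}^2,\\
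\E\big[\Gamma_{XX}+\Gamma_{YY}-2\Gamma_{XY}\big]=\sum_j\frac{2t\lambda_j}{1+t\lambda_j}\,\gamma_{jj}.
\end{gather*}
By~\eqref{eq:rank} and Cauchy--Schwarz, $\sum_{j\in J}\gamma_{jj}\le(D\sum_{i,j}\gamma_{ij}^2)^{1/2}$. Since $\Gamma\succeq0$, we have
\[
\gamma_{jj}=\sum_{y,z}\nu_y\psi_j(y)\,\Gamma_{yz}\,\nu_z\psi_j(z)\ge0\qquad\text{for all }j.
\]
Finally, $t\lambda_j>1$ for $j\notin J$, so
\begin{equation}\label{eq:high}
\sum_{j\notin J}\gamma_{jj}\le\sum_j\frac{2t\lambda_j}{1+t\lambda_j}\,\gamma_{jj}.
\end{equation}
Adding the two bounds proves (iii). \qed

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

Fix a feasible solution of \textbf{SDP} with value $Z$. Numerical precision is dealt with in Step~5. We have $Z>0$: otherwise $d$ would vanish identically on the connected graph $G$, contrary to~\eqref{eq:forb}. For the analysis, scale the capacities so that $Z=\frac14$. Put
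\[
\ell_{uv}=d_{uv}+\frac{1}{4\sum_{e\in E}c_e},\qquad
t=\frac1{256k^2L},\qquad
\beta=\frac{kL}{\sqrt h}.
\]
Then $\sum_{uv\in E}c_{uv}\ell_{uv}=\frac12$ and $\beta\ge k$. Let $\mathcal S$ be the family of all $S\subseteq V$ such that $S\cap R\subseteq A$ for some $A\in\mathcal A$. Steps 1 and 2 prove the following statement.

\medskip\noindent\textbf{Claim.} \emph{For every probability distribution $\pi^0$ on $R$ there is a set $S\in\mathcal S$ with $\pi^0(S)>0$ and $\cut(S)\le80\beta\,\pi^0(S)$.}

\medskip
The terminals with $\pi^0_z<\frac1{2p}=e^{-L}$ have total mass at most $\frac12$. Let $\pi$ be $\pi^0$ conditioned on the remaining terminals. Then $\pi\le2\pi^0$, and the nonzero values of $\pi$ are at least $e^{-L}$. Theorem~\ref{thm:local} supplies $f$, $\nu$ and $(X,Y)$. For our value of $t$ they satisfy
\begin{equation}\label{eq:plug}
\sum_{uv\in E}c_{uv}|f_u^2-f_v^2|\le16\beta,\qquad \E\,d_{XY}\le\frac1{8k}.
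\end{equation}
These objects appear only in the analysis, and the algorithm never computes them.

\medskip\noindent\textbf{Step 1:} \emph{Conditioning makes the labels nearly deterministic under $\nu$.}
For $T\subseteq R$ with $|T|\le r$ and an assignment $a\in[p]^T$ of positive probability, put
\[
d^a_{uv}=\PP[\sigma_u\ne\sigma_v\mid\sigma_T=a],\qquad
\Gamma^a_{yz}=1-d^a_{yz}-\sum_{i}x^a_{yi}x^a_{zi}\quad(y,z\in R).
\]
The matrix $\Gamma^a$ is the sum over $i$ of the conditional covariance matrices of $(\chi^i_z)_{z\in R}$. Up to a positive factor, each of these is a Schur complement of a matrix in~\eqref{eq:psd}. Hence $\Gamma^a\succeq0$. Moreover,
\begin{gather}
\Gamma^a_{yy}+\Gamma^a_{zz}-2\Gamma^a_{yz}=2d^a_{yz}-\sum_i(x^a_{yi}-x^a_{zi})^2\le2d^a_{yz},\label{eq:G1}\\
\Gamma^a_{zz}=1-\sum_i(x^a_{zi})^2\ge1-\max_ix^a_{zi}.\label{eq:G2}
\end{gather}
We write $\E_a$ for the average over $a$ drawn from $\PP_T$. By~\eqref{eq:cons}, $\E_ad^a_{uv}=d_{uv}$ for all $u,v\in V$.

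Draw $y,z_1,\dots,z_r$ independently from $\nu$. For $0\le j\le r$, let $H_j$ be the expected Shannon entropy, in nats, of $\sigma_y$ given $\sigma_{z_1},\dots,\sigma_{z_j}$. Since $H_0\le\ln p\le L$ and $H_r\ge0$, some $j<r$ has $H_j-H_{j+1}\le L/r$. This difference is the expected conditional mutual information of $\sigma_y$ and $\sigma_{z_{j+1}}$ given $\sigma_{z_1},\dots,\sigma_{z_j}$. We can therefore fix a set $T=\{z_1,\dots,z_j\}$ such that
\[
\sum_{y,z}\nu_y\nu_z\,I(\sigma_y;\sigma_z\mid\sigma_T)\le\frac Lr .
\]
The number $\Gamma^a_{yz}$ is the difference between the probabilities of the event $\sigma_y=\sigma_z$ under two laws: the conditional joint law, and the product of its marginals. Pinsker's inequality thus gives $\E_a(\Gamma^a_{yz})^2\le\frac12I(\sigma_y;\sigma_z\mid\sigma_T)$.

Apply Theorem~\ref{thm:local}(iii) to each $\Gamma^a$, restricted to the support of $\nu$, and average over $a$. The law of $(X,Y)$ does not depend on $a$. Using the concavity of the square root, then~\eqref{eq:G1}, \eqref{eq:plug} and $r\ge8k^2DL$, we obtain
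\begin{equation}\label{eq:var}
\E_a\sum_z\nu_z\Gamma^a_{zz}\le\sqrt{\frac{DL}{2r}}+2\,\E\,d_{XY}\le\frac1{4k}+\frac1{4k}=\frac1{2k}.
\end{equation}

\medskip\noindent\textbf{Step 2:} \emph{One cheap set.}
Draw $a$ from $\PP_T$, and independently draw $\theta$ uniformly from $[1-\frac1k,1]$. For $s>0$ and $i\in[p]$, let
\[
S_{s,i}=\{u\in V:\ f_u^2\ge s,\ \ x^a_{ui}>\theta\}.
\]
The terminals of $S_{s,i}$ lie in $A(a,i)$, so $S_{s,i}\in\mathcal S$. For fixed $s$ these sets are disjoint, because $\theta\ge\frac12$.

Given $a$, a terminal $z$ satisfies $\max_ix^a_{zi}>\theta$ with probability at least $1-k(1-\max_ix^a_{zi})$. By~\eqref{eq:G2} and~\eqref{eq:var},
\begin{equation}\label{eq:mass}
\E\int_0^\infty\sum_i\pi(S_{s,i})\,ds\ \ge\ \sum_z\pi_zf_z^2\,\big(1-k\,\E_a\Gamma^a_{zz}\big)\ \ge\ \frac12 .
\end{equation}

Now consider an edge $uv$ with $f_u\ge f_v$. If $s>f_u^2$, none of the sets $S_{s,i}$ cuts it. If $f_v^2<s\le f_u^2$, at most one of them does. If $s\le f_v^2$, then $S_{s,i}$ cuts it only when $\theta$ lies between $x^a_{ui}$ and $x^a_{vi}$. The expected number of such $i$ is at most
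\[
k\,\E_a\sum_i|x^a_{ui}-x^a_{vi}|\le2k\,\E_ad^a_{uv}\le2k\ell_{uv}.
\]
Since $2f_v^2\le f_u^2+f_v^2$, Theorem~\ref{thm:local}(i) and~\eqref{eq:plug} give
\begin{align}
\E\int_0^\infty\sum_i\cut(S_{s,i})\,ds
&\le\sum_{uv\in E}c_{uv}|f_u^2-f_v^2|+k\sum_{uv\in E}c_{uv}\ell_{uv}(f_u^2+f_v^2)\notag\\
&\le16\beta+2k\le18\beta .\label{eq:bdry}
\end{align}
Comparing~\eqref{eq:mass} with~\eqref{eq:bdry}, we find a set $S\in\mathcal S$ with $\pi(S)>0$ and
\[
\cut(S)\le40\beta\,\pi(S)\le80\beta\,\pi^0(S).
\]
This proves the Claim. Note for Step~5 that a lower bound of $0.45$ in~\eqref{eq:mass} would suffice.

\medskip\noindent\textbf{Step 3:} \emph{A fractional cover.}
Consider the linear program
\[
\min\Big\{\sum_{S\in\mathcal S}\omega_S\cut(S)\ :\ \omega\ge0,\ \ \sum_{S\ni z}\omega_S\ge1\text{ for all }z\in R\Big\}.
\]
Its dual maximizes $\alpha(R)=\sum_{z\in R}\alpha_z$ over $\alpha\ge0$, subject to $\alpha(S\cap R)\le\cut(S)$ for all $S\in\mathcal S$. Let $\alpha\ne0$ be dual feasible, and apply the Claim to $\pi^0=\alpha/\alpha(R)$. We get a set $S$ with $\pi^0(S)>0$ and
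\[
\alpha(R)\,\pi^0(S)\le\cut(S)\le80\beta\,\pi^0(S).
\]
So the dual is feasible and bounded by $80\beta$, and the primal has a solution $\omega$ of value at most $80\beta$.

We extend this cover to all of $V$. Let $g_u=\sum_{S\ni u}\omega_S$. For $\theta\in(0,1)$, add the set $\{u:g_u<\theta\}$ with weight $d\theta$. These sets contain no terminal, so they belong to $\mathcal S$. They cover $u$ with total weight $\max(0,1-g_u)$, and their total cost is at most
\[
\sum_{uv\in E}c_{uv}|g_u-g_v|\le\sum_S\omega_S\cut(S).
\]
We now have weights $\omega'$ on $\mathcal S$ that cover every vertex with total weight at least $1$, and $\sum_S\omega'_S\cut(S)\le160\beta$.

\medskip\noindent\textbf{Step 4:} \emph{A labeling.}
For each $S\in\mathcal S$ fix a label $A_S\in\mathcal A$ that contains $S\cap R$. Draw sets independently, with probabilities proportional to $\omega'$, until all vertices are covered. Give each vertex the label $A_S$ of the first drawn set $S$ that contains it. Algorithm~\ref{alg} allows all of these assignments.

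The endpoints of an edge $uv$ can receive different labels only if the first drawn set that meets $\{u,v\}$ contains exactly one of them. The sets that meet $\{u,v\}$ have total weight at least $1$. So this happens with probability at most the total weight of the sets that cut $uv$. The expected cost of the labeling is therefore at most
\[
\sum_S\omega'_S\cut(S)\le160\beta=640\beta Z .
\]
It follows that the Kleinberg--Tardos algorithm returns an allowed labeling of cost at most $1280\beta Z$. The terminals with label $A$ lie in the admissible set $A$, so every label class is admissible.

\medskip\noindent\textbf{Step 5:} \emph{Running time and precision.}
Both \textbf{SDP} and the labeling instance have size $p^{O(r)}\mathrm{poly}=\exp(O(k^2DL^2))\,\mathrm{poly}$. It remains to check that an approximate solution of \textbf{SDP} is enough.

Let $\eta=1/(40kp^{r+3})$. Suppose that all linear constraints hold exactly, while the matrices in~\eqref{eq:psd} are only known to be $\succeq-\eta I$. For $g\in\RR^R$, test the $i$th matrix on the vector $(-\sum_zg_zx^a_{zi},\,g)$, whose squared Euclidean norm is at most $(p+1)\sum_zg_z^2$. Summing over $i$ gives $\Gamma^a\succeq-\eta_aI$, where
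\[
\eta_a=\frac{p(p+1)\,\eta}{\PP[\sigma_T=a]},\qquad\text{so that}\qquad\E_a\eta_a\le2p^{r+2}\eta .
\]
Positive semidefiniteness was used only in~\eqref{eq:high}. We now have $\gamma_{jj}\ge-\eta_a$. The right side of~\eqref{eq:high} minus the left side is a combination of at most $p$ numbers $\gamma_{jj}$ with coefficients in $[0,1]$. So~\eqref{eq:high} holds up to an additive error $p\eta_a$, and the bound~\eqref{eq:var} grows by at most $2p^{r+3}\eta=\frac1{20k}$. The bound~\eqref{eq:mass} becomes $0.45$, which suffices.

Such a solution can be found by the ellipsoid method for rational polyhedra~\cite{GLS}. Scale the capacities to integers, and add the constraint that the objective is at most a given integer. At each query point, first check the linear constraints. If one of the matrices has an eigenvalue below $-\eta$, a rounded eigenvector gives a violated valid inequality of bit length polynomial in $p$ and $\ln(1/\eta)$. If no matrix has such an eigenvalue, stop. The method either stops at a solution of the required kind or proves that \textbf{SDP} is infeasible with the given bound. Binary search over the bound then yields a solution with $Z\le\OPT$, in time $p^{O(r)}\mathrm{poly}$. \qed

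\end{document}
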